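# The singular locus in infinite-level local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivanov and Weinstein proved that a basic Rapoport–Zink space of EL type, taken at infinite level and with fixed determinant, is cohomologically smooth at every $p$-divisible group without extra endomorphisms. We show that it is smooth nowhere else. More generally, for a basic local Shimura variety attached to any reductive group, and for each $\ell\neq p$, the $\ell$-cohomologically smooth locus is exactly the non-special locus. Small quasi-compact neighborhoods of a special point have infinite $\mathbb F_\ell$-cohomology. For moduli of local shtukas with arbitrary $b$ and $\mu$, the same holds at every point with a non-nilpotent infinitesimal automorphism.

## 1. Main theorem

Fix a prime $p$. A local Shimura datum $(\mathbf G,b,\mu)$ over $\mathbb Q_p$ determines a tower of smooth rigid-analytic spaces [SW20], the Rapoport–Zink towers being the standard examples. Let $\mathcal M$ be the limit of the tower over a complete algebraically closed field $C$, and let $\mathcal M^\tau$ be a fiber of its determinant morphism. Smoothness can be lost in the limit, and we want to know exactly where.

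Each point $x$ of $\mathcal M^\tau$ has a Lie algebra $\mathfrak s_x\subset\operatorname{Lie}\mathbf G^{\rm der}$ of infinitesimal automorphisms (§2.3). We call $x$ *special* if $\mathfrak s_x\ne0$. In the EL case this means that the $p$-divisible group at $x$ has extra endomorphisms.

Ivanov and Weinstein [IW] proved that the non-special locus is cohomologically smooth for basic EL data. Howe [How] extended this to all EL data and conjectured it in general. The only case of the converse that we know in the literature is the Lubin–Tate space of height 2. It is deduced in [IW] from the explicit semistable models of [Wei]. Our main theorem settles both directions for all basic data.

**Theorem 1.1.** *Let $(\mathbf G,b,\mu)$ be a basic local Shimura datum, and let $\ell\neq p$ be a prime.*

1. *An open subset of $\mathcal M^\tau$ is $\ell$-cohomologically smooth over $C$ if and only if it contains no special point.*
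2. *If $x\in\mathcal M^\tau(C)$ is special, there is an integer $j$ such that $H^j(U,\mathbb F_\ell)$ is infinite for every sufficiently small quasi-compact open neighborhood $U$ of $x$.*

There is no condition on $p$ or $\mathbf G$, and the degree $j$ is explicit. For example, at a point of the Lubin–Tate space of height $n$ with multiplication by a field of degree $m>1$, one can take $j=n-n/m$.

Most of the argument needs neither that $b$ is basic nor that $\mu$ is minuscule.

**Theorem 1.2.** *Let $b$ and $\mu$ be arbitrary, and let $\mathcal M^\tau$ be the space of local shtukas of §2.2. Its non-special locus is open and cohomologically smooth. If $x\in\mathcal M^\tau(C)$ and $\mathfrak s_x$ contains an element that is not nilpotent, then the conclusion of Theorem 1.1(2) holds at $x$ for every $\ell\ne p$.*

One case is not settled here: points where $\mathfrak s_x$ is nonzero and consists of nilpotent elements, when $b$ is not basic or $\mu$ is not minuscule.

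Smoothness of the non-special locus follows from the Jacobian criterion of Fargues–Scholze, by the method of [IW] and the tangent space calculation of [How]. We include a short proof for general groups in §3.2. The substance of this article is the converse. It cannot be reduced to CM points by density. Nor can it be reduced to semisimple endomorphisms of the given point, since there may be none besides the scalars (Example 2.3).

The proof runs as follows. An element $\xi\in\mathfrak s_x$ determines a subgroup $H\subset\mathbf G^{\rm der}$. We magnify $\mathcal M^\tau$ in the directions normal to $H$, and obtain a family over $\{0\}\cup\{p^n\}$. In the limit, the point $x$ is replaced by a closed subspace of a torsor under a $p$-adic Heisenberg group. A Gauss sum calculation gives a cohomology class on this torsor which is moved by the center of the Heisenberg group (Proposition 4.1). This class spreads out over the family, above a fixed neighborhood $U$ of $x$. It follows that elements of $\mathbf G^{\rm der}(\mathbb Q_p)$ arbitrarily close to $1$ act nontrivially on $H^j(U)$.

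Several ingredients have precedents. Finite Heisenberg groups govern the affinoids around CM points studied in [Wei], [BW], [IT], [Tok] and [Tak]. A deformation to the normal cone over $\{0\}\cup\{p^n\}$ appears in the proof of the Jacobian criterion [FS, §IV.4]. The rank one sheaves of §4 are those of Ramero [Ram] and Anschütz–Le Bras [AL].

For connected components, which are the setting of [IW], we obtain the following.

**Corollary 1.3.** *Let $(\mathbf G,b,\mu)$ be a basic local Shimura datum with $\mu$ nontrivial in every $\mathbb Q_p$-simple factor of $\mathbf G^{\rm ad}$. For a $C$-point $x$ of a connected component $\mathcal M^\circ$ of $\mathcal M$, the following are equivalent.*

1. *The point $x$ is not special. In the EL case, this says that its $p$-divisible group has no extra endomorphisms.*
2. *Some neighborhood of $x$ in $\mathcal M^\circ$ is cohomologically smooth.*
3. *For some $\ell\ne p$, the point $x$ has arbitrarily small quasi-compact open neighborhoods in $\mathcal M^\circ$ with finite $\mathbb F_\ell$-cohomology.*

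## 2. Review of local Shimura varieties at infinite level

### 2.1. The Fargues–Fontaine curve

All spaces are v-sheaves on perfectoid spaces over $C$, and locally profinite sets are regarded as such. Closed subspaces of a locally spatial diamond correspond to closed subsets that are stable under generalization.

For an affinoid perfectoid space $S$, let $X_S$ be the schematic Fargues–Fontaine curve, with its divisor $\infty$. Put
$$\mathbb B_e(S)=\mathcal O(X_S\setminus\infty),\qquad \mathbb B^+=\mathbb B^+_{\rm dR},\qquad\mathbb B=\mathbb B_{\rm dR}.$$
We write $B_e,B^+,B$ for the values of these sheaves on $C$, and $t$ for a uniformizer of $B^+$. There is an exact sequence of sheaves
$$0\to\mathbb Q_p\to\mathbb B_e\to\mathbb B/\mathbb B^+\to0.\tag{2.1}$$

Let $V$ be a finite-dimensional $\mathbb Q_p$-vector space and $\Xi\subset V\otimes B$ a $B^+$-lattice. We also write $\Xi$ for the sheaf $\Xi\otimes_{B^+}\mathbb B^+$. Gluing $V\otimes B_e$ to $\Xi$ gives a vector bundle $\mathcal E(\Xi)$ on $X_C$. Its sheafified $H^0$ and $H^1$ are
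$$\mathrm{BC}(\mathcal E(\Xi))=(V\otimes\mathbb B_e)\cap\Xi\qquad\text{and}\qquad(V\otimes\mathbb B)/(V\otimes\mathbb B_e+\Xi).$$
Both are partially proper locally spatial diamonds [FS, Proposition II.3.5]. We use the classification of vector bundles on $X_C$ freely. In particular, a bundle has only positive slopes if and only if it has no nonzero map to $\mathcal O$.

### 2.2. The space $\mathcal M^\tau$

Let $\mathbf G/\mathbb Q_p$ be a connected reductive group with derived group $G$, and put $\mathfrak g=\operatorname{Lie}G$. Let $b\in\mathbf G(\breve{\mathbb Q}_p)$, with associated $\mathbf G$-bundle $\mathcal E_b$. Let $\mu$ be a conjugacy class of cocharacters.

The sheaf $\mathcal M$ parametrizes the trivializations of $\mathcal E_b$ away from $\infty$ under which the completion of $\mathcal E_b$ at $\infty$ becomes a point of the Schubert cell
$$\mathbf G(\mathbb B^+)\mu(t)\mathbf G(\mathbb B^+)/\mathbf G(\mathbb B^+).$$
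The sign convention for $\mu$ will not matter. For minuscule $\mu$ this is the infinite-level local Shimura variety, and for EL data it is the Rapoport–Zink space; see [SW20, Lectures 23–24] and [IW, §3.2]. Pushing out to $\mathbf G/G$ maps $\mathcal M$ to a locally profinite set. We let $\mathcal M^\tau$ be a nonempty fiber.

Fix $x\in\mathcal M^\tau(C)$, enlarging $C$ if necessary. By the Cartan decomposition, the point of the Schubert cell defined by $x$ is $\mu(t)\mathbf G(B^+)$ for some cocharacter $\mu$ of $\mathbf G_{B^+}$. We call such a cocharacter *adapted* to $x$. Put
$$G_1=G(\mathbb B^+),\qquad G_b=\mu(t)G_1\mu(t)^{-1}.$$
Then $g\mapsto gx$ identifies $\mathcal M^\tau$ with
$$Y=G(\mathbb B_e)\cap G_1G_b,$$
where the product is taken as sheaves. Here one uses that the connected center of $\mathbf G$ is finite étale over $\mathbf G/G$, so that a factorization in $\mathbf G$ can locally be adjusted to one in $G$. The point $x$ becomes $1\in Y$.

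The group $G(\mathbb Q_p)$ acts on $Y$ on the left. The period map
$$\pi:Y\to\mathcal F=G_1\backslash G_1G_b$$
is a $G(\mathbb Q_p)$-torsor over an open subset of the Schubert cell $\mathcal F$. Indeed, its fiber over $G_1k$ consists of the trivializations of the $G$-bundle glued by $k$, so [FS, Theorem III.2.4] applies. In particular $Y$ is a partially proper locally spatial diamond. Every quasi-compact open subset of $Y$ has open stabilizer in $G(\mathbb Q_p)$.

Let $\mathfrak g\otimes B^+=\bigoplus\mathfrak g^i$ be the weight decomposition for $\mu$, and put
$$\mathfrak g_1=\bigoplus\mathfrak g^i,\qquad\mathfrak g_b=\bigoplus t^i\mathfrak g^i.$$
The subscripts $1$ and $b$ will have this meaning for every graded $B^+$-module. Let $Q,Q^-,N\subset G_{B^+}$ be the connected subgroups with Lie algebras $\mathfrak g^{\ge0}$, $\mathfrak g^{\le0}$ and $\mathfrak n=\mathfrak g^{<0}$. Put $N_1=\exp\mathfrak n_1$ and $N_b=\exp\mathfrak n_b$, so that $N_1\subset N_b$.

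**Lemma 2.1.** *The subsheaf $Y'=G(\mathbb B_e)\cap Q(\mathbb B^+)N_b$ is an open neighborhood of $x$ in $Y$, stable under specialization. The period map sends it to the open subspace $N_1\backslash N_b$ of $\mathcal F$. The open subspaces*
$$G(\mathbb B_e)\cap k_1Q(\mathbb B^+)N_bk_b,\qquad k_1\in G_1(C),\ k_b\in G_b(C),$$
*cover $Y$.*

*Proof.* An element of $G_1\cap G_b$ reduces modulo $t$ into $Q^-$, and its conjugate by $\mu(t)^{-1}$ reduces into $Q$. Hence reducing $k_1$ and $\mu(t)^{-1}k_b\mu(t)$ gives a well-defined morphism
$$G_1G_b\to G/Q^-\times Q\backslash G$$
to a product of flag varieties over $C$. We claim that $Q(\mathbb B^+)N_b$ is the preimage of the product of the big cells.

One inclusion is clear. Conversely, let $k_1k_b$ lie in the preimage. Then $k_1=k'n'$ and $k_b=k''n''$, with $k',k''\in Q(\mathbb B^+)$, $n'\in N_1$ and $n''\in N_b$. Moreover $k''$ reduces into $Q\cap Q^-$. So $n'k''$ reduces into $Q^-\subset QN$, and therefore lies in $Q(\mathbb B^+)N_1$. This proves the claim.

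In the same way, $N_1\backslash N_b$ is the preimage in $\mathcal F$ of the second big cell. The last assertion holds because the translates of a big cell cover the flag variety. ∎

### 2.3. The special locus

For a geometric point $y=gx$, put
$$\mathfrak s_y=\mathfrak g\cap\operatorname{Ad}(g)\mathfrak g_b.$$
These are the elements of $\mathfrak g$ that extend, through $y$, to sections of the adjoint bundle of $\mathcal E_b$. We call $y$ *special* if $\mathfrak s_y\neq0$. Howe's term is "very special".

For an EL datum whose algebra has center $\mathsf F$, the endomorphism algebra of the $p$-divisible group with its additional structure is $\mathsf F\oplus\mathfrak s_y$. So this definition agrees with [IW, §3.5]; see also [How, §3.3].

**Lemma 2.2.** *Let $\xi\in\mathfrak s_x$.*

1. *The semisimple part of $\xi$ lies in $\mathfrak s_x$.*
2. *If $\xi$ is semisimple, it is fixed by some cocharacter adapted to $x$.*
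3. *If $b$ is basic and $\mu$ is minuscule, then $\xi$ is fixed by some cocharacter adapted to $x$.*

*Proof.* (1) An element of $\mathfrak g\otimes B$ lies in $\mathfrak g_b$ exactly when its adjoint action preserves $\mathfrak g_b$. The semisimple part of $\operatorname{ad}\xi$ is a polynomial in $\operatorname{ad}\xi$ with coefficients in $\mathbb Q_p$.

(2) The centralizer $\mathbf M$ of $\xi$ in $\mathbf G$ is connected and reductive, and the orbit of $\xi$ is closed. Thus $\operatorname{Ad}(\mu(t))^{-1}\xi$ is a $B^+$-point of that orbit. Since $B^+$ is strictly henselian, this point equals $\operatorname{Ad}(k)\xi$ for some $k\in\mathbf G(B^+)$. Now apply the Cartan decomposition of $\mathbf M$ to $\mu(t)k\in\mathbf M(B)$.

(3) Choose an isomorphism of $\mathbb Q_p$-algebras $B^+\cong C[[t]]$. As $\mu$ is minuscule, $\mathbf G(B^+)$ acts on the Schubert cell through $\mathbf G(C)$. We may therefore take an adapted $\mu$ defined over $C$. Since $\xi\in\mathfrak g_b$, its weight decomposition is $\xi=\xi_0+\xi_{-1}$. Hence
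$$\operatorname{Ad}(\mu(t))^{-1}\xi=\xi_0+t\xi_{-1}.$$

The bundle $\mathcal E(\mathfrak g_b)$ is trivial because $b$ is basic, so the image of its endomorphism $\operatorname{ad}\xi$ is a direct summand. Therefore $\operatorname{ad}(\xi_0+t\xi_{-1})$ has saturated image in $\mathfrak g\otimes C[[t]]$. This image contains $t\xi_{-1}$, which is the bracket with the grading element. So it contains $\xi_{-1}$.

Reducing modulo $t$ and taking weights, we find $\xi_{-1}=[w,\xi_0]$ with $w\in\mathfrak g_C$ of weight $-1$. There is no weight $-2$, so $\xi=\operatorname{Ad}(\exp w)\xi_0$. The conjugate of $\mu$ by $\exp w\in G_1\cap G_b$ is adapted and fixes $\xi$. ∎

**Example 2.3.** The algebra $\mathfrak s_x$ can be nonzero and consist of nilpotent elements, even for basic EL data. Let $\nu\in M_2(\mathbb Q_p)$ be nonzero and nilpotent, and let $s,s'\in C$ be algebraically independent over $\mathbb Q_p$. By [SW13, Theorem B], the graph of $s+s'\nu$ in $\mathbb Q_p^4\otimes C$ defines a $p$-divisible group over $\mathcal O_C$ up to isogeny. It is a self-extension of a group of slope $1/2$, so it is isoclinic.

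Comparing coefficients of monomials in $s,s'$ shows that the rational matrices preserving this graph form the algebra $\mathbb Q_p[\nu]$. Thus the endomorphism algebra need not be semisimple. This corrects a statement in [IW, §3.5], on which the main theorem there does not depend.

## 3. Cohomological smoothness

### 3.1. Cohomology of diamonds

Fix $\ell\neq p$. Cohomology has coefficients in $\Lambda=\overline{\mathbb F}_\ell$ unless indicated otherwise, and Tate twists are ignored. All spaces whose cohomology we take are open in partially proper locally spatial diamonds of finite transcendence dimension. We use the following facts.

**(C1)** For $f:S'\to S$, the functor $Rf_!$ commutes with base change and colimits, and satisfies the projection formula [Sch, §22]. Cohomology commutes with cofiltered limits of spatial diamonds [Sch, Proposition 14.9]. So for $s\in S(C)$ we have
$$H^i_c(f^{-1}(s))=\varinjlim_{U\ni s}H^i(U,Rf_!\Lambda).$$
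If $S$ is a locally profinite set, then $H^i_c(S')$ is the space of compactly supported sections of a sheaf on $S$ with these stalks.

**(C2)** If a pro-$p$ group $K$ acts freely on $S$, then $H^i_c(S)$ is a smooth representation of $K$, with invariants $H^i_c(K\backslash S)$. The same holds for $H^i(S)$ if $S$ is quasi-compact. This follows from (C1) by averaging, since $p$ is invertible in $\Lambda$.

**(C3)** Cohomologically smooth morphisms are open, are stable under base change, and can be recognized v-locally on the base. Their dualizing complexes commute with base change. A quasi-compact space that is $\ell$-cohomologically smooth over $C$ has finite $\mathbb F_\ell$-cohomology [Sch, §23].

**(C4)** If $\mathcal E$ has positive slopes and degree $e$, then $\mathrm{BC}(\mathcal E)$ is cohomologically smooth of dimension $e$, and $R\Gamma(\mathrm{BC}(\mathcal E))=\Lambda$ [FS, Theorem IV.4.2 and Proposition V.2.1]. By duality $R\Gamma_c(\mathrm{BC}(\mathcal E))=\Lambda[-2e]$. Translations act trivially on it, the group being connected. All this holds over any geometric point.

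We also need two constructions.

*Classes of fibers.* Let $\mathcal S$ be an iterated $\mathbb A^1$-torsor of relative dimension $m$ over a profinite set $T$, with a section $0$. Its relative dualizing complex is $\Lambda[2m]$. So $0^!\Lambda=\Lambda[-2m]$, and there is a morphism $0_*\Lambda\to\Lambda[2m]$. Pulling it back along any $\phi:S\to\mathcal S$ gives a Gysin map
$$H^i_c(\phi^{-1}(0))\to H^{i+2m}_c(S).$$
This map is $H^*(S)$-linear. It commutes with proper pullback and with passage to fibers over $T$. If $\Omega\subset\phi^{-1}(0)$ is open, closed and profinite, we write $[\Omega]\in H_c^{2m}(S)$ for the image of its characteristic function.

Suppose that $T$ is a point and $\phi$ is étale. Then $H^0(S)$ is dual to $H_c^{2m}(S)$, and pairing with the class of a point is evaluation at that point. So the class of a point is nonzero. If every connected component of $S$ meets $\phi^{-1}(0)$, one such point from each component gives a basis of $H_c^{2m}(S)$.

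*Averaging.* Let $P=\mathrm{BC}(\mathcal E)$ be as in (C4). Suppose we have maps $f:S\to S_0$ and $f':S'\to S_0$, and a closed immersion of spaces over $S$,
$$S\times P\hookrightarrow S\times_{S_0}S'.$$
Restriction followed by integration over $P$ gives a morphism $f^*Rf'_!\Lambda\to\Lambda[-2e]$. Hence we get
$$\operatorname{av}:H^i(S_0,Rf'_!\Lambda)\to H^{i-2e}(S).\tag{3.1}$$
By base change, this construction is compatible with pullback in $S_0$ and in $S$. It is also compatible with replacing $S'$ by a closed subspace through which the immersion factors.

### 3.2. The Jacobian criterion

**Theorem 3.1** (Fargues–Scholze [FS, Theorem IV.4.2]). *Let $Z\to X_C$ be smooth and quasi-projective. In the sheaf of sections of $Z$, the locus of those $s$ for which $s^*\mathrm{Tan}_{Z/X_C}$ has only positive slopes is open, and is cohomologically smooth over $C$.*

**Proposition 3.2.** *For all $b$ and $\mu$, the non-special locus of $\mathcal M^\tau$ is open and cohomologically smooth.*

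*Proof.* By (C3) we may enlarge $C$ and use the description $Y$. We treat the chart $Y'$. The translated charts of Lemma 2.1 are handled identically.

Let $Z^0$ be the product of $Q$ with the affine space of $\mathfrak n_b$. This is a smooth affine $B^+$-scheme. The map $(k,w)\mapsto k\exp w$ identifies its generic fiber with the big cell $QN\subset G_B$. The big cell is the nonvanishing locus of
$$\Delta(g)=\det\bigl(\operatorname{Ad}g:\mathfrak n\to\mathfrak g/\mathfrak g^{\geq0}\cong\mathfrak n\bigr),$$
and $\Delta$ is a unit on $Z^0$.

Glue $Z^0$ to $G_B$ along the big cell. The result $\hat Z$ is smooth over $B^+$. It is quasi-affine, since it is covered by the affine opens $\Delta\ne0$ and $t\ne0$.

The Beauville–Laszlo lemma glues the algebras $\Gamma(\hat Z,\mathcal O)$ and $\mathcal O(G)\otimes B_e$ to an affine $X_C$-scheme. From its fiber at $\infty$, remove the complement of $\hat Z$. We obtain a quasi-affine $X_C$-scheme $Z$, which is $G$ away from $\infty$ and $\hat Z$ over $B^+$. It is smooth and of finite type by flat descent, and hence quasi-projective. A $\mathbb B^+$-point of $\hat Z$ factors through $Z^0$. So, by gluing again, the sheaf of sections of $Z$ is $Y'$.

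Let $g=kn$ be a geometric point of $Y'$. Trivialize the tangent bundle of $G$ by right translations. Then $g^*\mathrm{Tan}_{Z/X_C}$ is the bundle attached to the lattice
$$\operatorname{Ad}(k)(\mathfrak g^{\ge0}+\mathfrak n_b)=\operatorname{Ad}(k)(\mathfrak g_1+\mathfrak g_b)=\mathfrak g_1+\operatorname{Ad}(g)\mathfrak g_b.$$
This is the bundle studied in [How, §2.2]. As there, the Killing form identifies the dual lattice with $\mathfrak g_1\cap\operatorname{Ad}(g)\mathfrak g_b$. The space of global sections of the dual bundle is therefore $\mathfrak s_{gx}$. So the slopes are all positive exactly when $gx$ is not special, and Theorem 3.1 applies. ∎

## 4. A Gauss sum calculation

In this section $V=V'\oplus V''$ is a finite-dimensional $\mathbb Q_p$-vector space with an alternating form $\omega$ whose radical is $V''$. We are given a grading $V\otimes B^+=\bigoplus V^i$ compatible with this decomposition. We assume that $V''$ has weight $0$, and that $\omega(V^i,V^j)=0$ unless $i+j=0$.

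Let $\mathcal H=V\times\mathbb G_a$ be the Heisenberg group, with multiplication
$$(v,\zeta)(v',\zeta')=(v+v',\ \zeta+\zeta'+\tfrac12\omega(v,v')).$$
Put $V_{\max}=V_1+V_b$ and $V_{\min}=V_1\cap V_b$. Define
$$A=\mathrm{BC}(\mathcal E(V_{\max})),\qquad D=V_{\max}/V_1=A/V,\qquad P=\mathrm{BC}(\mathcal E(V_b)^{>0})\subset A,$$
where the superscript $>0$ denotes the part of positive slope. Set
$$c=\sum_{i<0}|i|\operatorname{rank}V^i,\qquad e=\deg\mathcal E(V_b)^{>0}.\tag{4.1}$$
Then $D$ is an iterated $\mathbb A^1$-torsor of dimension $c$. The bundle $\mathcal E(V_{\max})$ has degree $c$. Its slopes are nonnegative, since it contains a trivial bundle of the same rank.

Write $v^+$ and $v^-$ for the components of $v$ of positive and negative weight, and define
$$q:A\to\mathbb B/\mathbb B^+,\qquad q(v)=\tfrac12\omega(v^+,v^-).$$
For $v,w\in A$ we have $\omega(v,w)\equiv\omega(v^+,w^-)+\omega(v^-,w^+)$ modulo $\mathbb B^+$. Hence
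$$q(v+w)-q(v)=q(w)+\tfrac12\omega(v,w)+\omega(w^+,v).\tag{4.2}$$
The space we need is the $\mathbb Q_p$-torsor over $A$ given by
$$\hat A=\{(v,\zeta)\in A\times\mathbb B_e:\ \zeta\equiv q(v)\bmod\mathbb B^+\}\subset\mathcal H(\mathbb B_e).$$

For $w\in V$, the right side of (4.2) equals $\frac12\omega(w,v)$. So left multiplication makes $\hat A\to D$ an $\mathcal H(\mathbb Q_p)$-torsor. Each compact open $\Omega\subset\mathcal H(\mathbb Q_p)$ then has a class $[\Omega]\in H^{2c}_c(\hat A)$. Let $\gamma$ denote translation by the central element $(0,1)$.

For $w\in P$, the right side of (4.2) equals $\frac12\omega(v,w)$. So $\hat A$ is stable under right multiplication by $(w,0)$. The closed immersion $(\hat v,u)\mapsto(\hat v,\hat v\cdot(u,0))$ of $\hat A\times P$ into $\hat A\times\hat A$ gives, by (3.1), a map
$$\operatorname{av}:H^i_c(\hat A)\to H^{i-2e}(\hat A).$$
It commutes with $\mathcal H(\mathbb Q_p)$. When $P=0$ it simply forgets supports.

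**Proposition 4.1.** *There are classes $a,a'\in H_c^{c+e}(\hat A)$ and a compact open subgroup $\Omega\subset\mathcal H(\mathbb Q_p)$ such that $\alpha=\operatorname{av}(a)\in H^{c-e}(\hat A)$ satisfies*
$$(\gamma^*\alpha-\alpha)\cup a'=[\Omega].$$

*Proof.* The space $\hat A$ is the product of $V''$ with the corresponding space for $V'$. Multiplying by the characteristic function of a $\mathbb Z_p$-lattice in $V''$ reduces us to the case $V''=0$. We then follow the classical evaluation of the absolute value of a Gauss sum.

*Step 1: the character sheaves.* Fix a smooth character $\psi:\mathbb Q_p\to\Lambda^\times$ with $\psi(1)\ne1$. For $f:S\to\mathbb B/\mathbb B^+$, let $\rho:S_f\to S$ be the pullback of the torsor (2.1). Let $\mathcal L(f)$ be the sheaf of $\psi$-coinvariants of $\rho_!\Lambda$. This is a rank one local system. It satisfies $\mathcal L(f+f')=\mathcal L(f)\otimes\mathcal L(f')$, and it is trivial if $f$ lifts to $\mathbb B_e$.

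The group $\mathbb Q_p$ is a union of pro-$p$ groups. Therefore $H^i_c(S,\mathcal L(f)^{\pm1})$ is the space of $\psi^{\pm1}$-coinvariants of $H_c^i(S_f)$.

Let $\mathcal K=\mathcal L(q)\boxtimes\mathcal L(q)^{-1}$ on $A\times A$. Write the points of $A\times A$ as $(v+w,v)$. Since $\omega(v,w)\in\mathbb B_e$, equation (4.2) gives
$$\mathcal K\cong\mathcal L(q(w))\otimes\mathcal L(\omega(w^+,v)).$$

*Step 2: integration over $v$.* Fix a geometric point $w$ of $A$. The torsor attached to $v\mapsto\omega(w^+,v)$ is $\mathrm{BC}(\mathcal E_w)$, where $\mathcal E_w$ is the extension of $\mathcal E(V_{\max})$ by $\mathcal O$ with lattice
$$\{(v,\zeta):v\in V_{\max},\ \zeta-\omega(w^+,v)\in\mathbb B^+\}.$$
The lattices $V_{\max}$ and $V_{\min}$ are dual under $\omega$. So this extension splits exactly when $w$ lies in
$$\mathcal R=\ker\bigl(A\to(V\otimes\mathbb B)/(V\otimes\mathbb B_e+V_{\min}),\quad w\mapsto w^+\bigr).$$
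This is a closed subspace of $A$, because the target is separated.

Suppose the extension does not split. Write $\mathcal E(V_{\max})=\mathcal E^{>0}\oplus\mathcal O^k$. Then $\mathcal E_w=\mathcal E'\oplus\mathcal O^k$, where $\mathcal E'$ is a nonsplit extension of $\mathcal E^{>0}$ by $\mathcal O$. A nonzero map $\mathcal E'\to\mathcal O$ would split this extension, so $\mathcal E'$ has positive slopes. By (C4), $\mathbb Q_p$ acts trivially on $H_c^*(\mathrm{BC}(\mathcal E_w))$, and the $\psi$-coinvariants vanish. By base change we conclude that
$$R\Gamma_c(A\times A,\mathcal K)=R\Gamma_c(\{w\in\mathcal R\},\mathcal K).\tag{4.3}$$

*Step 3: integration over $w$.* For $w\in A$ we have $w^+\in V_1$ and $w-w^+\in V_b$. Also $(V\otimes\mathbb B_e)\cap V_1=V$. So $w\in\mathcal R$ is equivalent to $w^+\in V+V_{\min}$, which is equivalent to $w\in V+V_b$. Thus
$$\mathcal R=V+\mathrm{BC}(\mathcal E(V_b))=P\oplus\mathcal R_0$$
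for a finite-dimensional $\mathbb Q_p$-vector space $\mathcal R_0$.

For $w_0\in\mathcal R_0$, the sheaf $\mathcal K$ is trivial on $\{w=w_0\}$ by Step 2. It is then trivial on $\{w\in w_0+P\}$, because translation by $P$ lifts to $\hat A$. By (C1), the complex (4.3) therefore consists of the compactly supported sections of a complex on $\mathcal R_0$ whose stalks are $R\Gamma_c(A\times P)$. These stalks are nonzero and lie in degree $2(c+e)$.

It follows that (4.3) lies in degree $2(c+e)$, and that its restriction map to $\{w\in P\}$ is nonzero.

By the Künneth formula, $R\Gamma_c(A,\mathcal L(q))$ and $R\Gamma_c(A,\mathcal L(q)^{-1})$ lie in single degrees $m$ and $m'$, with $m+m'=2(c+e)$. Since $-1$ is a sum of four squares in $\mathbb Q_p$, quaternion multiplication gives an element of $\mathrm{GL}_4(\mathbb Q_p)$ carrying $q^{\oplus4}$ to $-q^{\oplus4}$ on $A^4$. Hence $4m=4m'$, and so $m=m'=c+e$.

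*Step 4: lifting to $\hat A$.* By Steps 1 and 3, there are $a,a'\in H_c^{c+e}(\hat A)$ such that the image of $a\boxtimes a'$ in (4.3) has nonzero restriction to $\{w\in P\}$. The same is true of $(\gamma^*a-a)\boxtimes a'$, because $\psi(1)\ne1$. So this last class is nonzero on the preimage of $\{w\in P\}$, which is
$$\{(\hat v\cdot(u,s),\hat v)\}\cong\hat A\times P\times\mathbb Q_p.$$
By (C1), it is nonzero on the fiber over some $s\in\mathbb Q_p$. After translating $a$ we may take $s=0$. Integration over $P$ is an isomorphism by (C4). The projection formula now gives
$$(\gamma^*\alpha-\alpha)\cup a'\neq0\quad\text{in }H^{2c}_c(\hat A).$$

*Step 5: normalization.* By (C2), this class comes from $\Omega\backslash\hat A$ for some compact open subgroup $\Omega$. The space $\Omega\backslash\hat A$ is étale over $D$. We check that each of its connected components meets the fiber over $0$.

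Any point of $D$ lies, together with $0$, in a connected quasi-compact open $D'$. The group $\mathcal H(\mathbb Q_p)$ is an increasing union of compact open subgroups, so over $D'$ the torsor $\hat A$ reduces to one of them. Thus $\Omega\backslash\hat A$ restricts to a disjoint union of finite étale covers of $D'$. Each of these meets the fiber over $0$.

By §3.1, our class is therefore a nonzero linear combination of classes $[\Omega h_i]$, where the cosets lie in distinct components. Multiplying $a'$ by a locally constant function makes it equal to a single $[\Omega h]$. Translating $a$ and $a'$ makes it $[h^{-1}\Omega h]$, as required. ∎

## 5. Proof of the main theorem

### 5.1. A dilatation of $G$

Fix $x\in\mathcal M^\tau(C)$, and a nonzero $\xi\in\mathfrak g$ that is fixed by an adapted cocharacter $\mu$. We assume that we are in one of two cases:

- **(S)** $\xi$ is semisimple;
- **(N)** $\xi$ is nilpotent and $b$ is basic.

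Using the Killing form, put $\lambda=\langle\xi,\cdot\rangle$ and $\omega(v,v')=\lambda([v,v'])$. We define a connected subgroup $H\subset G$, with Lie algebra $\mathfrak h\subset\ker\lambda$, and set
$$V=\ker\lambda/\mathfrak h.$$

In case (S), let $M$ be the centralizer of $\xi$ in $G$, and let $H$ be its derived group. Then $\mathfrak g=\mathfrak h\oplus\mathfrak z\oplus[\xi,\mathfrak g]$, where $\mathfrak z$ is the center of $\operatorname{Lie}M$. We have $V=V'\oplus V''$, with $V'=[\xi,\mathfrak g]$ and $V''=\mathfrak z\cap\ker\lambda$. The radical of $\omega$ on $V$ is $V''$. The cocharacter $\mu$ preserves $V'$ and acts trivially on $V''$.

In case (N), let $H$ be the identity component of the stabilizer of the line $\mathbb Q_p\xi$. An element $v\in\mathfrak h$ spans a solvable algebra together with $\xi$. So $\langle\xi,v\rangle=0$ by Lie's theorem. Since $\omega(v,v')=\langle[\xi,v],v'\rangle$, the radical of $\omega$ on $\ker\lambda$ is exactly $\mathfrak h$. Thus $V=V'$ is symplectic.

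In case (N) we also have $P=0$. Indeed, $\mathcal E(\mathfrak g_b)$ is a constant bundle of Lie algebras, and $\xi$ is a constant section of it. So its subquotient $\mathcal E(V_b)$ is trivial.

In both cases $H$ preserves $\ker\lambda$, while $\mu$ normalizes $H$ and fixes $\lambda$. So $V$ is graded as in §4, and we use the notation of that section. We shall prove the following statement.

**Theorem 5.1.** *In cases (S) and (N), there is an open neighborhood $W$ of $x$ such that $H^{c-e}(U)$ is infinite-dimensional for every quasi-compact open $U$ with $x\in U\subset W$.*

Let $I\subset\mathcal O(G)$ be the ideal of $H$. The left-invariant form $\lambda$ defines a section of the conormal bundle $I/I^2$. Choose a lift $z\in I$, and put
$$\tilde G=\operatorname{Spec}\ \mathcal O(G)[\epsilon]\bigl[I/\epsilon,\ z/\epsilon^2\bigr].$$
This is an iterated dilatation of $G\times\mathbb A^1$ in the sense of [BLR, §3.2]. It equals $G\times\mathbb A^1$ where $\epsilon\neq0$. Its fiber at $\epsilon=0$ maps into $H$.

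**Lemma 5.2.**

1. *Let $R$ be a $\mathbb Q_p[\epsilon]$-algebra without $\epsilon$-torsion. Then $\tilde G(R)$ consists of those $g\in G(R)$ which are congruent modulo $\epsilon^2$ to $h(1+\epsilon v)$, with $h\in H(R/\epsilon^2)$ and $v\in\ker\lambda\otimes R$. In particular $\tilde G$ is a group scheme over $\mathbb A^1$.*
2. *The fiber of $\tilde G$ over $(1,0)\in G\times\mathbb A^1$ is $\mathcal H$. For $v\in\ker\lambda$, the arc $\exp(\epsilon v+\epsilon^2v'+\cdots)$ specializes to $(v,\lambda(v'))$.*

*Proof.* (1) The functions in $I$ are divisible by $\epsilon$ at $g$ exactly when $g\bmod\epsilon$ lies in $H$. Since $H$ is smooth, we can then write $g\equiv h(1+\epsilon v)$ modulo $\epsilon^2$, with $v\in\mathfrak g\otimes R$. By the choice of $z$, we have $z(g)\equiv\epsilon\lambda(v)$ modulo $\epsilon^2$. This gives the description of $\tilde G(R)$.

This set is a subgroup, because $H$ preserves $\ker\lambda$. The fiber powers of $\tilde G$ are flat over $\mathbb A^1$, so $\tilde G$ is a group scheme.

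(2) A point of the fiber is determined by the values of the functions $f/\epsilon$, for $f\in I$, and of $z/\epsilon^2$. The map $f\mapsto f/\epsilon$ is $\mathcal O(G)$-linear. So it equals $df(v)$ for a unique point $v$ of $\mathfrak g/\mathfrak h$. Moreover $\lambda(v)=\epsilon\cdot z/\epsilon^2=0$.

On the given arc, these coordinates specialize to $v\bmod\mathfrak h$ and to $\lambda(v')+z_2(v)$. Here $z_2$ is the quadratic term of $z\circ\exp$, which vanishes on $\mathfrak h$. Specialization therefore defines a surjection from $\ker\lambda\times\mathbb G_a$ onto the fiber. By the Campbell–Hausdorff formula, it is a homomorphism for the Heisenberg law. Its kernel is $\mathfrak h\times0$. ∎

### 5.2. The degeneration of $Y$

Let $T=\{0\}\cup\{p^n:n\ge n_0\}\subset\mathbb Q_p$. We increase $n_0$ whenever convenient. Consider the sheaf of pairs $(\epsilon,\tilde g)$, where $\epsilon\in T$, the point $\tilde g\in\tilde G(\mathbb B_e)$ lies over $\epsilon$, and its image $g\in G(\mathbb B_e)$ lies in $Y$. Over $T\setminus\{0\}$ this sheaf is $Y\times(T\setminus\{0\})$.

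Every function on $G$ has poles of bounded order on $Y$. Choose generators $f_i$ of $I$. Since $p$ is a unit in $B^+$, the coordinates $f_i/\epsilon$ and $z/\epsilon^2$ have poles of order at most some fixed $k$ on the locus $\epsilon\ne0$. The pairs satisfying this bound form a closed subspace of $Y\times T\times\mathrm{BC}(\mathcal O(k))^m$, for some $m$.

Let $\tilde Y$ be the smallest closed subspace of it that contains the locus $\epsilon\neq0$. This does not change if $k$ is increased. The projection
$$r:\tilde Y\to Y\times T$$
is partially proper, and it is an isomorphism over $\epsilon\ne0$. For an open $U\subset Y$, write $\tilde U=r^{-1}(U\times T)$, with fibers $\tilde U_\epsilon$. Finally put $F=r^{-1}(x,0)$.

**Lemma 5.3.** *Let $S$ be one of $\tilde Y$, $\tilde Y'$ or $\tilde Y\times P$. A closed subspace $Z\subset S$ that contains the locus $\epsilon\ne0$ is all of $S$.*

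*Proof.* The map $S\to\tilde Y$ is open and partially proper. The set $S\setminus Z$ is open and stable under specialization, and hence so is its image. The complement of that image is then a closed subspace of $\tilde Y$ containing the locus $\epsilon\ne0$. By minimality, the image is empty. ∎

The lemma applies in particular to the condition that a section of $\mathbb B$ lies in $\mathbb B^+$. This condition is closed, because each $t^{-k}\mathbb B^+/\mathbb B^+$ is separated.

We now extend the period map to $\epsilon=0$. Put $\mathfrak n^H=\mathfrak n\cap(\mathfrak h\otimes B^+)$, and choose a graded complement $\mathfrak v$ to it in $\mathfrak n$. Since $\lambda$ vanishes on $\mathfrak n$, we have $\mathfrak v\cong V^{<0}$ and $\mathfrak v_b/\mathfrak v_1=D$.

Let $\delta_\epsilon$ act by $1$ on $\mathfrak n^H$ and by $\epsilon$ on $\mathfrak v$. The bracket
$$[w,w']_\epsilon=\delta_\epsilon^{-1}[\delta_\epsilon w,\delta_\epsilon w']$$
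is graded, and polynomial in $\epsilon$. Through the Campbell–Hausdorff formula, it makes $\mathfrak n_1\times T\subset\mathfrak n_b\times T$ into groups over $T$. Let
$$\tilde{\mathcal F}=(\mathfrak n_1\times T)\backslash(\mathfrak n_b\times T),$$
with the section $0$ given by the trivial coset.

Filtering by weights exhibits $\tilde{\mathcal F}\to T$ as an iterated torsor under the groups $t^i\mathfrak g^i/\mathfrak g^i$, for $i<0$. So it is an iterated $\mathbb A^1$-torsor, of some dimension $d$. For $\epsilon\ne0$, the map $\exp\circ\,\delta_\epsilon$ identifies $\tilde{\mathcal F}_\epsilon$ with $N_1\backslash N_b$.

For $\epsilon=0$, the summand $\mathfrak v$ is an abelian ideal. This gives a projection
$$\tilde{\mathcal F}_0\to\mathcal F^H=\exp\mathfrak n_1^H\backslash\exp\mathfrak n_b^H$$
with fiber $D$ over $0$. By homogeneity it is v-locally a product, so it is cohomologically smooth.

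Modulo $\epsilon^2$, the element $\exp(\delta_\epsilon w)$ has the form $h(1+\epsilon v)$ with $h\in H$ and $v\in\mathfrak n$. By Lemma 5.2(1), we may therefore regard $\exp(\delta_\epsilon w)$ as a point of $\tilde G$, depending algebraically on $(\epsilon,w)$.

**Lemma 5.4.** *There is a morphism $w:\tilde Y'\to\mathfrak n_b$ such that*
$$\tilde g\in\tilde G(\mathbb B^+)\cdot\exp(\delta_\epsilon w).\tag{5.1}$$
*The induced map $\tilde\pi:\tilde Y'\to\tilde{\mathcal F}$ is the period map for $\epsilon\ne0$. The fiber $F$ is a closed subspace of $\hat A$, and $\tilde\pi|_F$ is the projection to $D$.*

*Proof.* Write a point of the big cell of $G_B$ as $kn$, with $k\in Q$ and $n\in N$. The subset $(Q\cap H)\exp\mathfrak n^H$ is dense in $H_B$, by a comparison of Lie algebras. Hence the $\mathfrak v$-component of $\log n$ vanishes on $H$. So
$$w=\delta_\epsilon^{-1}(\log n)$$
is a regular function on the preimage of the big cell in $\tilde G_B$. It defines a map $w:\tilde Y'\to\mathfrak n\otimes\mathbb B$. The condition $w\in\mathfrak n_b$ and the condition (5.1) hold for $\epsilon\neq0$, by the definition of $Y'$. By Lemma 5.3, they hold everywhere.

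On $F$ we have $n=1$, so $w\in\mathfrak v_b$ and $\exp(\delta_\epsilon w)=(w,0)\in\mathcal H$. Write $\tilde g=(v,\zeta)$. Then (5.1) says that
$$v-w\in V_1,\qquad\zeta-\tfrac12\omega(v,w)\in\mathbb B^+.$$
The first condition shows that $v\in A$, and that $v$ and $w$ have the same image in $D$. It also gives $\omega(v,w)=\omega(v^+,w)\equiv\omega(v^+,v^-)$. So the second condition says that $\zeta\equiv q(v)$. ∎

### 5.3. Construction of the classes

Take $a,a',\alpha,\Omega$ from Proposition 4.1.

**Lemma 5.5.** *After shrinking $T$, there are an open neighborhood $W\subset Y'$ of $x$ and a class $\tilde\alpha\in H^{c-e}(\tilde W)$ with $\tilde\alpha|_F=\alpha|_F$.*

*Proof.* Suppose first that $P=0$. By (C1), the class $a|_F\in H_c^{c}(F)$ extends to $H^c(W\times T,Rr_!\Lambda)$ for small $W$ and $T$. Forgetting supports gives $\tilde\alpha$.

Otherwise we are in case (S), and $P\subset[\xi,\mathfrak g]\otimes\mathbb B_e$. Fix a faithful representation $\mathbf G\subset\mathrm{GL}_m$. A section $u$ of $P$ strictly raises the Harder–Narasimhan filtration of the vector bundle attached to $\mathcal E_b$. So $u^m=0$, and $\exp u\in G(\mathbb B_e)\cap G_b$. Right multiplication by $\exp u$ therefore preserves $Y$.

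By Lemma 5.2, $\exp(\epsilon u)$ is a point of $\tilde G$, equal to $(u,0)$ at $\epsilon=0$. By Lemma 5.3, right multiplication by it preserves $\tilde Y$. Define
$$r':\tilde Y\times P\to Y\times T,\qquad(\tilde g,u)\mapsto(g\exp(-u),\epsilon),$$
and
$$\iota:\tilde Y\times P\to\tilde Y\times_{r,\,Y\times T,\,r'}(\tilde Y\times P),\qquad(\tilde g,u)\mapsto(\tilde g,\ \tilde g\exp(\epsilon u),\ \epsilon u).$$

To study these maps, choose an $M$-equivariant projection $\mathfrak{gl}_m\to[\xi,\mathfrak g]$. Compose it with the logarithm series truncated in degree $m$, and call the resulting regular map $L:G\to[\xi,\mathfrak g]$. Then $L(\exp u)=u$ for $u\in P$. Also $L$ vanishes on $H$, because the projection kills every matrix that commutes with $\xi$. So $L/\epsilon$ is regular on $\tilde G$.

This has two consequences. First, $\iota$ is a closed immersion. Indeed, for a point $(\tilde g,\tilde g',u')$ of the target, put $u=(L/\epsilon)(\tilde g^{-1}\tilde g')$. The image of $\iota$ is defined by the closed conditions
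$$u\in P,\qquad\tilde g'=\tilde g\exp(\epsilon u),\qquad u'=\epsilon u,$$
and $(\tilde g,u)$ gives the inverse map on it.

Second, $r'^{-1}(x,0)=F\times\{0\}$. Indeed, on this fiber $g=\exp u$ lies in $H$, so $u=L(g)=0$.

By (C1), the class $a|_F$ extends to $\tilde a\in H^{c+e}(W\times T,Rr'_!\Lambda)$ for small $W$ and $T$. Let $\tilde\alpha=\operatorname{av}(\tilde a)$, formed as in (3.1) using $\iota$. Over $(x,0)$, the map $\iota$ is the restriction to $F$ of the immersion that defines $\operatorname{av}$ on $\hat A$. Hence $\tilde\alpha|_F=\operatorname{av}(a)|_F$. ∎

Now let $U\subset W$ be any quasi-compact open neighborhood of $x$. Let $K\subset G(\mathbb Q_p)$ be an open pro-$p$ subgroup that stabilizes $U$. Choose $\eta\in\mathfrak g$ with $\lambda(\eta)=1$, and put
$$\gamma_\epsilon=\exp(\epsilon^2\eta).$$
After shrinking $T$, all the $\gamma_\epsilon$ lie in $K$.

Apply Lemma 5.2 to a ring of convergent power series in $\epsilon$. It shows that $\gamma_\epsilon$ lifts to a continuous section $\tilde\gamma:T\to\tilde G(\mathbb Q_p)$, with $\tilde\gamma(0)=(0,1)\in\mathcal H$. By Lemma 5.3, left multiplication by $\tilde\gamma$ preserves $\tilde Y$, and hence $\tilde U$. Put
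$$\beta=\tilde\gamma^*\tilde\alpha-\tilde\alpha\in H^{c-e}(\tilde U).$$
Restricting the identity of Proposition 4.1 to $F$ gives
$$\beta|_F\cup a'|_F=[\Omega]|_F\quad\text{in }H^{2c}_c(F).\tag{5.2}$$

### 5.4. Nonvanishing

**Lemma 5.6.** *For all sufficiently small $\epsilon\ne0$ in $T$, the restriction $\beta_\epsilon\in H^{c-e}(U)$ is nonzero.*

*Proof.* Let $\Sigma$ be the locally profinite set of $\mathbb Q_p$-points of $\tilde G$ lying over $K\times T$. On $\tilde\pi^{-1}(0)$ we have $w\in\mathfrak n_1$. By (5.1), the point $\tilde g$ then has coordinates in $\mathbb B_e\cap\mathbb B^+=\mathbb Q_p$. So the part of $\tilde\pi^{-1}(0)$ over $K\times T$ is open and closed in $\tilde\pi^{-1}(0)$, and it is a closed subspace of $\Sigma$. Its fiber over each $\epsilon\ne0$ is all of $K$.

Choose a compact open $\tilde\Omega\subset\Sigma$ with $\tilde\Omega\cap\mathcal H(\mathbb Q_p)=\Omega$. We may shrink $K$ and $T$, replacing $\tilde\Omega$ by its part over the new $K\times T$. We can then assume that every fiber $\tilde\Omega_\epsilon$ is a group. Indeed, $\tilde\Omega$ contains the identity section near $\epsilon=0$. Moreover, the pairs $(h,h')\in\tilde\Omega\times_T\tilde\Omega$ with $h^{-1}h'\notin\tilde\Omega$ form a compact set, whose image in $K\times K\times T$ misses $(1,1,0)$.

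Below, $[\tilde\Omega]$ denotes the class of the intersection of $\tilde\Omega$ with the relevant zero fiber. We extend (5.2) in three steps.

First, let $F'$ be the fiber of $\tilde U_0\to\mathcal F^H$ over $0$. It maps to $D$, so there is a class $[\tilde\Omega]\in H_c^{2c}(F')$. On $F'$ we have $\exp(\delta_0w)\in N_1$, and hence $g\in G(\mathbb Q_p)$. So $F'$ maps to the locally profinite set $G(\mathbb Q_p)$, with fiber $F$ over $1$.

By (C1), the class $a'|_F$ extends to some $a''\in H_c^{c+e}(F')$, and (5.2) persists over a neighborhood of $1$. Shrink $K$, and multiply $a''$ by the characteristic function of $K$. We obtain
$$\beta|_{F'}\cup a''=[\tilde\Omega]\quad\text{in }H_c^{2c}(F').$$

Second, apply the Gysin map attached to $\tilde U_0\to\mathcal F^H$. The projection $\tilde{\mathcal F}_0\to\mathcal F^H$ is cohomologically smooth. So the Gysin map of its fiber $D$ carries a generator of $H^{2c}_{\{0\}}(D)$ to a generator of $H^{2d}_{\{0\}}(\tilde{\mathcal F}_0)$. By linearity over $H^*(\tilde U_0)$, we get
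$$\beta|_{\tilde U_0}\cup\kappa_0=[\tilde\Omega]\quad\text{in }H^{2d}_c(\tilde U_0)$$
for some class $\kappa_0$ with compact support.

Third, apply (C1) to $\tilde U\to T$. The class $\kappa_0$ extends to some $\kappa\in H^*_c(\tilde U)$. The classes $\beta\cup\kappa$ and $[\tilde\Omega]$ in $H_c^{2d}(\tilde U)$ agree over $0$, and so they agree over a neighborhood of $0$. For small $\epsilon\ne0$ this gives
$$\beta_\epsilon\cup\kappa_\epsilon=[\tilde\Omega_\epsilon]\quad\text{in }H_c^{2d}(U).$$

Now $\tilde\Omega_\epsilon$ is an open subgroup of $K$, and $\tilde\Omega_\epsilon\backslash U$ is étale over $N_1\backslash N_b$. The class $[\tilde\Omega_\epsilon]$ is the pullback of the class of a point of this quotient. The class of a point is nonzero, and pullback is injective by (C2). Therefore $\beta_\epsilon\ne0$. ∎

*Proof of Theorem 5.1.* We have $\beta_\epsilon=\gamma_\epsilon^*\tilde\alpha_\epsilon-\tilde\alpha_\epsilon$. So by Lemma 5.6, $\gamma_\epsilon$ acts nontrivially on $H^{c-e}(U)$ for all small $\epsilon\ne0$. Since $\gamma_\epsilon\to1$, no open subgroup of $K$ acts trivially. But $H^{c-e}(U)$ is a smooth representation of $K$ by (C2). It must therefore be infinite-dimensional. ∎

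### 5.5. Proof of Theorems 1.1 and 1.2

The non-special locus is open and cohomologically smooth by Proposition 3.2.

Let $x\in\mathcal M^\tau(C)$ be special. If $\mathfrak s_x$ contains a non-nilpotent element, then Lemma 2.2(1) and (2) put us in case (S). If it does not, and the datum is basic and minuscule, then Lemma 2.2(3) puts us in case (N). For quasi-compact $U$ we have $H^j(U)=H^j(U,\mathbb F_\ell)\otimes\Lambda$. So Theorem 5.1 proves Theorem 1.1(2) and completes Theorem 1.2, with $j=c-e$ as in (4.1).

It remains to finish Theorem 1.1(1). Suppose that an open subset contains a special point. It contains the rank one generalization of that point, which is also special. After enlarging $C$, it thus contains a special $C$-point. By (C3) and Theorem 1.1(2), it is not $\ell$-cohomologically smooth. ∎

For the Lubin–Tate example of §1, take $\xi$ to be a generator of trace zero of the field of degree $m$. Then $e=0$ and $c=(n-1)-(n/m-1)=n-n/m$.

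### 5.6. Proof of Corollary 1.3

A connected component of $\mathcal M$ lies in a single $\mathcal M^\tau=Y$. By Theorem 1.1 and (C3), it is enough to show that the connected components of $Y$ are open.

We first show that non-special points are dense. Since $b$ is basic, $\mathfrak j=H^0(X_C,\mathcal E(\mathfrak g_b))$ is an inner form of $\mathfrak g$ over $\mathbb Q_p$, unchanged by extension of $C$. Since $\mu$ is minuscule, $\mathcal F$ is a flag variety, on which $\mathfrak j$ acts by vector fields. The kernel of this action is an ideal of $\mathfrak j$. It is zero by the hypothesis on $\mu$.

If $y$ is special, some nonzero element of $\mathfrak j$ gives a vector field that vanishes at $\pi(y)$. So $\pi(y)$ does not lie over the generic point of the algebraic flag variety. The points that do lie over the generic point are dense in $\mathcal F$, and $\pi$ is open. This proves density.

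Now let $K\subset G(\mathbb Q_p)$ be compact open, and let $U\subset Y$ be the preimage of a connected affinoid in the rigid space $K\backslash Y$. The group $K$ acts transitively on $\pi_0(U)$. By density, Proposition 3.2 and (C3), the space $U$ contains a nonempty connected quasi-compact open subset. This subset has open stabilizer, and hence so does the component of $U$ containing it. Thus $\pi_0(U)$ is finite. The spaces $U$ cover $Y$, so the connected components of $Y$ are open. ∎
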